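\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\prt}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dv}{div}

\title[Brownian particles in a Navier--Stokes flow]
{Pathwise non-uniqueness for Brownian particles\\ in a Navier--Stokes flow of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

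\begin{abstract}
Let $u$ be a suitable Leray solution of the unforced Navier--Stokes equations
in $\R^3$, and consider the equation for its stochastic Lagrangian trajectories:
\[X_t=x+W_t+\int_0^t u(s,X_s)\,ds.\]
Pathwise uniqueness is known for almost every $x$, and for every $x$ when the
initial velocity $u_0$ is in $H^{1/2}$.

We prove that it need not hold for every $x$, and we find the sharp bound on
the dimension of the exceptional set. If $0\le\sigma<1/2$ and $u_0\in H^\sigma$,
this set has Hausdorff dimension at most $1-2\sigma$. For each $d<1-2\sigma$
there is a Leray solution with $u_0\in H^\sigma$ for which no strong solution
exists from any point of a compact set of dimension $d$. In the plane, we show
that the McKean--Vlasov equation for the vorticity has no strong solution when
it starts from a point vortex of large circulation.
\end{abstract}

\maketitle

\section{Introduction}\label{sect-intro}

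We study a Brownian particle carried by a viscous incompressible fluid in $\R^3$.
The velocity $u$ and the pressure $\pr$ of the fluid satisfy
\begin{equation}\label{NS}
\prt_tu+\dv(u\otimes u)+\nabla\pr=\tfrac12\Delta u,\qquad \dv u=0,\qquad u(0)=u_0,
\end{equation}
and the position of the particle satisfies
\begin{equation}\label{SDE}
X_t=x+W_t+\int_0^tu(s,X_s)\,ds,
\end{equation}
where $W$ is a standard Brownian motion. The case of viscosity $\nu$ and noise
$\sqrt{2\nu}\,W$ reduces to this one by a linear change of time. Solutions to
\eqref{SDE} are called stochastic Lagrangian trajectories. They are the basis of
the representation of \eqref{NS} due to Constantin and Iyer \cite{CI}.

Every divergence free $u_0\in L^2$ gives rise to a global weak solution of
\eqref{NS}, called a Leray solution. Is the path of the particle then determined
by its starting point and the noise? Zhang and Zhao \cite{ZZ} constructed a weak
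solution to \eqref{SDE} for every $x$. Galeati \cite{Ga}, extending work of
Robinson and Sadowski \cite{RS} on the equation without noise, proved pathwise
uniqueness for Lebesgue almost every $x$, and for every $x$ if $u_0\in H^{1/2}$.
This leaves open whether \eqref{SDE} is strongly well posed for every Leray
solution and every $x$.

Our main result is that it is not. Let
\begin{equation}\label{def-N}
\calN(u)=\{x\in\R^3:\text{ pathwise uniqueness fails for \eqref{SDE}}\}.
\end{equation}
We prove that for $0\le\sigma<1/2$,
\begin{equation}\label{sharp}
\sup\{\dim\calN(u):\ u\text{ is a Leray solution with }u_0\in H^\sigma\}=1-2\sigma,
\end{equation}
where $\dim$ is Hausdorff dimension and Leray solutions are required to satisfy
the local energy inequality. Thus the exponent $1/2$ in \cite{Ga} cannot be
lowered, while ``almost every $x$'' can be improved to ``every $x$ outside a set
of dimension at most one.'' In our examples uniqueness in law holds and there is
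no strong solution. The precise statements are in Section \ref{sect-prelim}.

The examples are singular at time $0$, and they have no bearing on blow-up from
smooth data. We do not decide whether uniqueness in law holds for all Leray
solutions and all $x$. The supremum in \eqref{sharp} is attained for $\sigma=0$;
we do not know whether it is for $\sigma>0$.

The idea behind the examples comes from Bass and Burdzy \cite{BB}, who disproved
pathwise uniqueness for certain obliquely reflecting Brownian motions in a
quadrant. They follow two solutions with the same noise as they leave the corner,
and compute the factor by which the gap between them grows on each geometric
scale. When the gap grows faster than the scale itself, a vanishing initial gap
survives in the limit. We use this comparison with the core of a vortex in place
of the corner. The gap is now stretched by shear and noise rather than by
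reflection.

Much is known about \eqref{SDE} when the drift is only assumed to lie in a
function space. Krylov and R\"ockner \cite{KR} proved strong well-posedness in
$L^q_tL^p_x$ with $3/p+2/q<1$, and R\"ockner and Zhao \cite{RZ} treated cases of
equality. Hess-Childs and Rowan \cite{HR} constructed drifts of negative H\"older
regularity with no strong solution. The closest earlier counterexample is that of
Luo and Zhao \cite{LZ}. By placing a suitable profile at the parabolic scale
$\sqrt t$, they obtained a divergence free drift in the endpoint class
$L^\infty_tL^3_x$ with no strong solution, which disproves a conjecture in
\cite{RZ}. Our drift has to solve \eqref{NS}, so that only its initial value can
be chosen. To our knowledge no counterexample of this kind was known.

There is a parallel question in the plane, where the vorticity equation is the
forward equation of a McKean--Vlasov equation. Barbu, R\"ockner and Zhang
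\cite{BRZ} proved a weak uniqueness theorem for measures as initial data, and
showed that the solution is strong if the initial law has a density in $L^4$. We
show that the latter conclusion does not extend to all initial laws.

Section \ref{sect-prelim} contains the results we quote, our theorems, and a
sketch of the argument. Similarity variables are introduced in Section
\ref{sect-sim}, and the rate at which a vortex stretches an infinitesimal gap is
estimated in Section \ref{sect-stretch}. Section \ref{sect-two} passes to finite
gaps, and Section \ref{sect-nonuni} deduces non-uniqueness for drifts close to a
vortex. In Section \ref{sect-three} we construct a Leray solution of this type.
The upper bound in \eqref{sharp} is proved in Section \ref{sect-size}. Section
\ref{sect-notation} lists the notation.

\section{Preliminaries}\label{sect-prelim}

A \emph{Leray solution} is a weakly continuous function $u:[0,\infty)\to L^2(\R^3)$
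in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ with the following properties. It solves
\eqref{NS} in the sense of distributions, with
$\pr=(-\Delta)^{-1}\dv\dv(u\otimes u)$. For $s=0$ and for almost every $s>0$,
\[\|u(t)\|_2^2+\int_s^t\|\nabla u\|_2^2\le\|u(s)\|_2^2,\qquad t\ge s.\]
Finally it is suitable, that is, in the sense of distributions
\begin{equation}\label{LEI}
\prt_t|u|^2+|\nabla u|^2+\dv\big((|u|^2+2\pr)u\big)\le\tfrac12\Delta|u|^2.
\end{equation}
Such a solution exists for each divergence free $u_0\in L^2$. For almost every
$t$ the function $u(t)$ is continuous, and $\int_0^T\|u(t)\|_\infty\,dt<\infty$
for all $T$, so \eqref{SDE} is meaningful. Let $S_t=e^{t\Delta/2}$ and let $\calP$
be the projection onto divergence free fields. Then $u(t)=S_tu_0+Q(u,u)(t)$, where
\begin{equation}\label{def-Q}
Q(v,v')(t)=-\frac12\int_0^tS_{t-s}\calP\dv(v\otimes v'+v'\otimes v)(s)\,ds.
\end{equation}
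See \cite{CKN,FGT,LR} for these facts, and \cite{LR} for weak--strong uniqueness
and the standard bounds on $S_t\calP\dv$.

A solution to \eqref{SDE} is a continuous process satisfying the equation and
adapted to a filtration $\{\calF_t\}$ for which $W$ is a Brownian motion. It is
\emph{strong} if it is adapted to the augmented filtration of $W$.
\emph{Pathwise uniqueness} means that two solutions on an interval $[0,T]$ with
the same $x$, filtration and $W$ are indistinguishable.

The following known results are needed only in Section \ref{sect-size}.

\begin{proposition}\label{known}
Let $u$ be a Leray solution.\\
(i) {\rm(\cite{ZZ})} For every $x$ there is a solution to \eqref{SDE} on some
probability space.\\
(ii) {\rm(\cite{Ga})} If $u_0\in H^{1/2}$, pathwise uniqueness holds for every $x$.\\
(iii) {\rm(\cite{CKN}, in the form of \cite[Lemma 2.2]{ESS})} There are absolute
constants $\eps_*,c>0$ such that
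$\int_0^1\int_{B(0,1)}(|u|^3+|\pr|^{3/2})\le\eps_*$ implies
$\|u(1)\|_{C^2(B(0,1/4))}\le c$.
\end{proposition}

The next two theorems together give \eqref{sharp}.

\begin{theorem}\label{main-theorem}
Suppose $0\le\sigma<1/2$ and $0\le d<1-2\sigma$, or else $\sigma=0$ and $d=1$.
There exist $T>0$, a Leray solution $u$ with $u_0\in H^\sigma$ that is smooth on
$(0,T]\times\R^3$, and a non-empty compact set $F$ with $\dim F=d$, such that the
following hold for every $x\in F$.\\
(i) The solution to \eqref{SDE} on $[0,T]$ is unique in law.\\
(ii) There are two solutions $X$ and $X'$, with the same filtration and the same
Brownian motion, such that almost surely $X_t\ne X'_t$ for all $t\in(0,T]$.\\
(iii) There is no strong solution on any interval $[0,t]$, $t>0$.
\end{theorem}

\begin{theorem}\label{size-theorem}
If $u$ is a Leray solution with $u_0\in H^\sigma$, $0\le\sigma<1/2$, then
$\dim\calN(u)\le1-2\sigma$. For $x\notin\calN(u)$, \eqref{SDE} has a unique strong
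solution.
\end{theorem}

For $x\in\R^2$ let $x^\perp=(-x_2,x_1)$ and $K(x)=x^\perp/|x|^2$. The
McKean--Vlasov equation for a point vortex of circulation $2\pi R$ is
\begin{equation}\label{MV}
X_t=W_t+R\int_0^t(K*\mu_s)(X_s)\,ds,
\end{equation}
where $\mu_s$ is the density of $X_s$. We require that $s\mapsto\mu_s$ be
continuous with values in $L^1\cap L^\infty$ for $s>0$.

\begin{theorem}\label{plane-theorem}
There is $R_0$ such that for every $R\ge R_0$ and $T>0$, statements (i)--(iii) of
Theorem \ref{main-theorem} hold for \eqref{MV}.
\end{theorem}

Here is how the examples work. The Lamb--Oseen vortex is the planar solution
$RO_t$ of \eqref{NS}, where
\begin{equation}\label{def-O}
O_t(x)=\frac{x^\perp}{|x|^2}\big(1-e^{-|x|^2/2t}\big).
\end{equation}
A particle started at its center is at distance about $\sqrt t$ at time $t$, so it
stays in the region where the shear has order $R/t$. Shear alone would turn the
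gap between two nearby particles towards the streamline, where it stops growing.
But the noise keeps moving the pair to places where the streamline has another
direction. As a result the logarithm of the gap gains at least a constant times
$R^{2/3}$, on average, between times $t$ and $et$. The logarithm of the scale
gains only $1/2$. For large $R$ we are in the situation of \cite{BB}.

In \cite{BB} the initial gap is chosen using the future of the path. We bound a
negative moment of the gap instead, which keeps both solutions adapted.

A vertical column of such vortices has infinite energy per unit length at time
$0$. We therefore give the core a positive width, except at heights in a Cantor
set. This field is no longer an exact solution, and it is too large for the usual
perturbation theory. However, the width varies slowly with the height, and the
centrifugal force of a swirl is a gradient up to a vertical derivative. These two
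facts allow us to correct it to an exact solution with an error that the particle
does not feel.

We write $c,c_1,c_2,\dots$ for positive constants that need not be the same in
different formulas. They are absolute in Sections \ref{sect-sim} and
\ref{sect-stretch}; later they may depend on $R$ and on other fixed data. Points
of $\R^3$ are written $x=(x_h,z)$ with $x_h\in\R^2$. In the plane $x_h$ means $x$.

\section{Similarity variables}\label{sect-sim}

In this section we make the motion in the planar vortex time homogeneous and
write its linearization in polar coordinates. We have
$O_t(x)=t^{-1/2}V(x/\sqrt t)$, where
\begin{equation}\label{def-V}
V(y)=\Omega(|y|)\,y^\perp,\qquad \Omega(\rho)=\int_0^{1/2}e^{-a\rho^2}\,da.
\end{equation}
The field $V$ and its first and second derivatives are bounded. The shear rate
\begin{equation}\label{def-g}
g(\rho)=-\rho\,\Omega'(\rho)
\end{equation}
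satisfies $0<g(\rho)\le\min(\rho^2/4,2/\rho^2)$ for $\rho>0$.

If $dX_t=RO_t(X_t)\,dt+dW_t$, then $Y_\tau=e^{-\tau/2}X_{e^\tau}$ solves
\begin{equation}\label{def-Y}
dY_\tau=\big(RV(Y_\tau)-\tfrac12Y_\tau\big)\,d\tau+d\wt W_\tau,
\end{equation}
where $d\wt W_\tau=e^{-\tau/2}\,dW_{e^\tau}$ is again a Brownian differential.
Consider \eqref{def-Y} with $Y_0=y$. Rotating $Y_\tau$ by the angle
$-R\int_0^\tau\Omega(|Y_s|)\,ds$ removes the term $RV$ and leaves an
Ornstein--Uhlenbeck process. Hence the law of $\rho_\tau=|Y_\tau|$ does not depend
on $R$, the process $\rho$ never vanishes if $y\ne0$, and
\begin{equation}\label{radial}
|Y_1|\le e^{-1/2}|y|+|G|,
\end{equation}
where $G$ is a standard normal vector in $\R^2$ independent of the past before
time $0$.

The derivative of $Y_\tau$ with respect to $y$ in the direction of a unit vector
$\xi_0$ is $e^{-\tau/2}\xi_\tau$, where
\begin{equation}\label{def-xi}
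\frac{d\xi_\tau}{d\tau}=R\,\nabla V(Y_\tau)\,\xi_\tau.
\end{equation}

\begin{lemma}\label{polar}
Suppose $y\ne0$ and let $\psi_\tau$ be the angle from $Y_\tau$ to $\xi_\tau$.
There is a one-dimensional Brownian motion $\wh W$, independent of $\rho$, such that
\begin{align}
d\psi&=-Rg(\rho)\cos^2\psi\,d\tau+\rho^{-1}\,d\wh W,\label{eq-psi}\\
d\log|\xi|&=-Rg(\rho)\sin\psi\cos\psi\,d\tau.\label{eq-log}
\end{align}
\end{lemma}

\begin{proof}
The processes $\ol W=\int\rho^{-1}Y\cdot d\wt W$ and
$\wh W=-\int\rho^{-1}Y^\perp\cdot d\wt W$ are independent Brownian motions. By
It\^o's formula,
\[d\rho=\Big(\frac1{2\rho}-\frac\rho2\Big)d\tau+d\ol W,\qquad
d\arg Y=R\Omega(\rho)\,d\tau-\rho^{-1}\,d\wh W.\]
The first equation shows that $\rho$ is a function of $\ol W$. Next,
\[\nabla V(Y)\xi=\Omega(\rho)\xi^\perp-g(\rho)|\xi|\cos\psi\,Y^\perp/\rho.\]
Taking scalar products with $\xi$ and $\xi^\perp$ gives \eqref{eq-log} and
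$d\arg\xi=R(\Omega(\rho)-g(\rho)\cos^2\psi)\,d\tau$. Subtracting the equation for
$\arg Y$ gives \eqref{eq-psi}.
\end{proof}

\section{Stretching in the vortex}\label{sect-stretch}

We now estimate the growth of $\xi$ over one unit of time. The power $2/3$ below
is familiar from the Lyapunov exponents of noisy shear flows; see \cite{BG,CE}.
We need a bound that is uniform in the initial direction. It comes from a finite
time version of the identity between Lyapunov exponents and Fisher information
used by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP}.

\begin{proposition}\label{stretch}
There are $c_1,c_2>0$ such that for all sufficiently large $R$, all $y\in\R^2$ and
all unit vectors $\xi_0$,
\[\E\log|\xi_1|\ge c_1R^{2/3}\,\mathbf 1_{\{|y|\le30\}}-\log R-\log(1+|y|)-c_2.\]
\end{proposition}

\begin{proof}
The left hand side is continuous in $y$, so we may assume $y\ne0$. Condition on
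the whole path of $\rho$. By Lemma \ref{polar}, $\psi$ is then a non-degenerate
diffusion on the circle, with coefficients that are continuous in time and smooth
in space. For $\tau>0$ it has a positive density $m_\tau$ with respect to
normalized arc length, which is a classical solution of
\begin{equation}\label{FP}
\prt_\tau m=\frac1{2\rho^2}m''+Rg(\rho)\,(m\cos^2\psi)'.
\end{equation}
Integrals without limits in this proof are with respect to normalized arc length.
Set
\[H(\tau)=\int m_\tau\log m_\tau\ge0,\qquad I(\tau)=\int\frac{(m_\tau')^2}{m_\tau},
\qquad \ell(\tau)=\E\big[\log|\xi_\tau|\bigm|\rho\big].\]

\emph{Step 1.} By \eqref{FP}, integration by parts and \eqref{eq-log},
\[\frac{dH}{d\tau}=-\frac I{2\rho^2}-2Rg(\rho)\int m\sin\psi\cos\psi
=-\frac I{2\rho^2}+2\frac{d\ell}{d\tau}.\]
Let $\tau_0=R^{-2}\le1/2$. Since $g$ is bounded, $|\ell(\tau_0)|\le c$. Therefore
\begin{equation}\label{entropy}
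2\ell(1)\ge-c-H(\tau_0)+\int_{1/2}^1\frac{I(\tau)}{2\rho_\tau^2}\,d\tau.
\end{equation}

\emph{Step 2.} Let $\rho_*=\sup_{\tau\le1}\rho_\tau$, and let $m^0$ be the density
at time $\tau_0$ of the solution to \eqref{eq-psi} with the drift removed. It is a
wrapped normal density with variance at least $(R\rho_*)^{-2}$, so
$m^0\le c(1+R\rho_*)$. The relative entropy of two marginals is at most that of
the path laws. By Girsanov's theorem and the boundedness of $\rho g(\rho)$,
\[\int m_{\tau_0}\log\frac{m_{\tau_0}}{m^0}
\le\frac12\int_0^{\tau_0}\big(R\rho_\tau g(\rho_\tau)\big)^2\,d\tau\le c.\]
Thus $H(\tau_0)\le c+\log(1+R\rho_*)$. Since $\E\rho_*\le|y|+c$,
\begin{equation}\label{H0}
\E H(\tau_0)\le c+\log R+\log(1+|y|).
\end{equation}

\emph{Step 3.} Suppose that $1\le\rho_\tau\le2$ for $\tau\in[1/2,1]$. This event
has probability at least $c$ when $|y|\le30$, whatever the value of $R$. We show
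that the shear then forces $m$ to concentrate. For $0<\eps\le1$ let
\[h(\psi)=\frac{\sin\psi\cos\psi}{\cos^2\psi+\eps^2},\qquad\text{so that}\qquad
h'(\psi)=\frac{\cos^2\psi+\eps^2\cos2\psi}{(\cos^2\psi+\eps^2)^2}.\]
We have $|h|\le1/(2\eps)$, $|h''|\le c\eps^{-3}$, and
\[h'(\psi)\cos^2\psi\ge1-\frac{3\eps^2}{\cos^2\psi+\eps^2},\qquad
\int\frac{\eps^2}{\cos^2\psi+\eps^2}\le\eps.\]
So by \eqref{FP},
\[\frac d{d\tau}\int hm_\tau\le c\eps^{-3}-Rg(\rho_\tau)\big(1-3\eps\|m_\tau\|_\infty\big).\]
Integrate over $[1/2,1]$. Since $g$ is bounded above and away from $0$ on $[1,2]$,
\[R\le c_3\eps^{-3}+c_4R\,\eps\int_{1/2}^1\|m_\tau\|_\infty\,d\tau.\]
The choice $\eps=(2c_3/R)^{1/3}$ gives
$\int_{1/2}^1\|m_\tau\|_\infty\,d\tau\ge cR^{1/3}$. On the other hand
$\|m_\tau\|_\infty\le1+2\pi\int|m'_\tau|\le1+2\pi I(\tau)^{1/2}$. For large $R$ it
follows that $\int_{1/2}^1I(\tau)\,d\tau\ge cR^{2/3}$. Now take expectations in
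\eqref{entropy} and use \eqref{H0}.
\end{proof}

By Proposition \ref{stretch} we can fix $R_0>1$ such that for $R\ge R_0$ and all
$y$ and $\xi_0$,
\begin{equation}\label{def-R0}
1-\E\log|\xi_1|+(3-|y|/3)\log R\le-1.
\end{equation}
Indeed, the term $R^{2/3}$ dominates if $|y|\le30$, and $4-|y|/3\le-|y|/5$
otherwise. From now on $R\ge R_0$ is fixed.

\section{Separation of two particles}\label{sect-two}

We next show that two particles driven by the same noise are unlikely to be close
in similarity variables, even if their drifts contain small errors. Negative
moments of the gap are a standard tool for stochastic flows; see \cite{BS}. In
this section the filtration is indexed by $\tau$.

\begin{proposition}\label{two}
For each $a>0$ there exist $\theta,c>0$ and an integer $k_0<0$ with the following
property. Let $n<k\le k_0$ be integers. Suppose that on $[n,k]$
\begin{align*}
dY&=\big(RV(Y)-\tfrac12Y+f_\tau\big)\,d\tau+d\wt W,\\
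dY'&=\big(RV(Y')-\tfrac12Y'+f'_\tau\big)\,d\tau+d\wt W,
\end{align*}
where $f,f'$ are progressively measurable and $|f_\tau|,|f'_\tau|\le e^{2a\tau}$.
Suppose that $Y_n,Y'_n$ are $\calF_n$ measurable, $Y_n$ is standard normal, and
$|Y_n-Y'_n|=1$. Then
\[\P(|Y_k-Y'_k|\le\delta)\le c\,(\delta^\theta+e^{a\theta k}),\qquad\delta>0.\]
\end{proposition}

\begin{proof}
For integers $j\in[n,k]$ put
\[D_j=|Y_j-Y_j'|,\qquad\Phi_j=-\log D_j+|Y_j|\log R.\]
Let $N$ be the first $j$ with $D_j<e^{aj}$, and $N=\infty$ if there is none. We
consider one step from $j$ to $j+1\le k$ on the event $\{N>j\}$.

\emph{Step 1.} Let $\ol Y,\ol Y'$ solve \eqref{def-Y} on $[j,j+1]$, starting from
$Y_j,Y'_j$. Let $\xi$ solve \eqref{def-xi} along $\ol Y$ with
$\xi_j=(Y'_j-Y_j)/D_j$. Since $\nabla V$ and $\nabla^2V$ are bounded, Gronwall's
inequality gives the deterministic bounds
\begin{gather*}
|Y_{j+1}-\ol Y_{j+1}|+|Y'_{j+1}-\ol Y'_{j+1}|\le ce^{2aj},\qquad
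\big|\log|\xi_{j+1}|\big|\le c,\\
|\ol Y'_{j+1}-\ol Y_{j+1}|\ge D_j/c,\qquad
|\ol Y'_{j+1}-\ol Y_{j+1}-e^{-1/2}D_j\xi_{j+1}|\le cD_j^2.
\end{gather*}
On $\{N>j\}$ we have $e^{2aj}\le e^{ak_0}D_j$. We can therefore choose $k_0$ and
$\delta_0>0$ so that on this event $|Y_{j+1}-\ol Y_{j+1}|\le1$,
$D_{j+1}\ge D_j/(2c)$, and
\[D_{j+1}\ge e^{-1}|\xi_{j+1}|D_j\qquad\text{if }D_j\le\delta_0.\]

\emph{Step 2.} On $\{N>j,\ D_j\le\delta_0\}$, Step 1 and \eqref{radial} give
\[\Phi_{j+1}-\Phi_j\le Z:=1-\log|\xi_{j+1}|+(1+|G|-|Y_j|/3)\log R,\]
where $G$ is standard normal and independent of $\calF_j$. Since $\E|G|\le2$,
\eqref{def-R0} shows that $\E[Z\mid\calF_j]\le-1$. Also
$|Z-\E[Z\mid\calF_j]|\le c(1+|G|)$. So for a small fixed $\theta>0$,
\[\E[e^{\theta Z}\mid\calF_j]\le e^{-\theta}(1+c\theta^2)\le e^{-\theta/2}.\]
On $\{N>j,\ D_j>\delta_0\}$ we have instead
$e^{\theta\Phi_{j+1}}\le cR^{\theta|Y_{j+1}|}$. The right hand side has bounded
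expectation, because $Y$ differs from a stationary Ornstein--Uhlenbeck process by
at most a constant. Adding the two cases,
\[\E[e^{\theta\Phi_{j+1}};N\ge j+1]\le e^{-\theta/2}\,\E[e^{\theta\Phi_j};N\ge j]+c.\]

\emph{Step 3.} Since $\E e^{\theta\Phi_n}\le c$, iteration gives
$\E[D_j^{-\theta};N\ge j]\le c$ for $n\le j\le k$. By Markov's inequality
$\P(N=j)\le ce^{a\theta j}$ and $\P(D_k\le\delta,N\ge k)\le c\delta^\theta$. Sum
the first bound over $j<k$ and add the second.
\end{proof}

\section{Non-uniqueness}\label{sect-nonuni}

We apply Proposition \ref{two} to the equation
\begin{equation}\label{SDEb}
X_t=W_t+\int_0^tb(s,X_s)\,ds,\qquad0\le t\le T,
\end{equation}
in $\R^2$ or $\R^3$. Throughout this section $b$ is continuous for $t>0$, is
Lipschitz in $x$ uniformly for $t$ in compact subsets of $(0,T]$, and satisfies
\begin{equation}\label{b-bound}
|b(t,x)|\le ct^{-1/2}.
\end{equation}

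\begin{lemma}\label{law}
The law of $(X,W)$ is the same for all solutions to \eqref{SDEb}.
\end{lemma}

\begin{proof}
At positive times all solutions are Markov with the same transition probabilities
$P_{s,t}$, and $W$ is a function of $X$. So it is enough to show that the marginals
$\mu_t,\mu_t'$ of two solutions agree. Their distance
$\delta(t)=\sup_A|\mu_t(A)-\mu'_t(A)|$ is non-increasing. Suppose
$\delta(t_0)=\delta_0>0$. Since $|X_t-W_t|\le c\sqrt t$, there is $L$ such that, for
all $t$, both marginals give mass at most $\delta_0/2$ to the complement of
$B(0,L\sqrt t)$.

By Girsanov's theorem, \eqref{b-bound} and the Cauchy--Schwarz inequality,
$P_{t,2t}(y,A)\ge c\,\P(y+W_t\in A)^2$. If $|y|\le L\sqrt t$ and
$\P(W_t\in A)\ge1/2$, this is at least a constant $c_1=c_1(L)>0$. The last
condition holds for $A$ or for its complement. Hence the distance between
$P_{t,2t}(y,\cdot)$ and $P_{t,2t}(y',\cdot)$ is at most $1-c_1$ for
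$y,y'\in B(0,L\sqrt t)$.

For $t\le t_0/2$, the positive and negative parts of $\mu_t-\mu'_t$ each give mass
at least $\delta_0/2$ to this ball. Therefore
$\delta(2t)\le\delta(t)-c_1\delta_0/2$. Applying this with $t=2^{-j}t_0$, $j\ge1$,
contradicts $\delta\le1$.
\end{proof}

\begin{theorem}\label{general}
Suppose in addition that for some $R\ge R_0$ and $\gamma>0$,
\begin{equation}\label{close}
|b_h(t,x)-RO_t(x_h)|\le ct^{\gamma-1/2}\big(1+|x|/\sqrt t\,\big).
\end{equation}
Then statements (i)--(iii) of Theorem \ref{main-theorem} hold for \eqref{SDEb}.
\end{theorem}

\begin{proof}
Statement (i) is Lemma \ref{law}. For a negative integer $n$ with $e^n<T$, let
$X^n_t=W_t$ and $X'^n_t=W_t+e^{n/2}\mathbf e_1$ for $t\le e^n$. After time $e^n$ let
both processes solve $dX=b\,dt+dW$. By \eqref{b-bound} the triples $(X^n,X'^n,W)$
are tight. Let $(X,X',W)$ be a subsequential limit in law as $n\to-\infty$.

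The increments of $W$ after any time are independent of the past of the triple,
since this property is preserved by weak limits. By the Skorokhod representation
theorem and dominated convergence, $X$ and $X'$ satisfy \eqref{SDEb}. Thus they are
solutions with a common filtration and Brownian motion.

To see that they differ, let
\[T_0=\inf\{t>0:|W_t|>t^{(1-\gamma)/2}\},\]
which is almost surely positive. The horizontal parts of $e^{-\tau/2}X^n_{e^\tau}$
and $e^{-\tau/2}X'^n_{e^\tau}$ satisfy the equations and initial conditions of
Proposition \ref{two}. By \eqref{b-bound} and \eqref{close}, the errors $f,f'$ are
at most $ce^{\gamma\tau/2}$ as long as $e^\tau\le T_0\wedge1$. Apply the proposition
with $a=\gamma/8$ to the solutions obtained by replacing $f,f'$ by $0$ after time
$\log T_0$. For all sufficiently small $t$ of the form $e^k$ and all $n<k$, we get
\[\P\big(|X^n_t-X'^n_t|<\delta\sqrt t\,\big)\le c(\delta^\theta+t^{a\theta})+\P(T_0\le t).\]
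The event is open, so the bound passes to the limit. Letting $\delta\to0$, we find
that $\P(X_t=X'_t)\to0$ as $t=e^k\to0$. But $X-W$ and $X'-W$ solve the same
ordinary differential equation, which is locally Lipschitz on $(0,T]$. So the event
$\{X_t=X_t'\}$ does not depend on $t\in(0,T]$. This proves (ii).

For (iii) we use Girsanov's argument, as in \cite{BB}. A strong solution on $[0,t]$,
$t\le T$, has the form $\Psi(W)$ with $\Psi$ measurable. Lemma \ref{law} on $[0,t]$
would then give $X=\Psi(W)=X'$ on that interval, contrary to (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane-theorem}]
Theorem \ref{general} applies to $b=RO_t$. It remains to check that \eqref{MV} has
the same solutions as \eqref{SDEb} with this drift. Let $G_t$ be the density of
$W_t$, so that $K*G_t=O_t$.

If $X$ solves \eqref{SDEb}, then $|X|^2$ is a squared Bessel process of dimension
two, because $x\cdot O_t(x)=0$. The law of $X_t$ is rotation invariant by Lemma
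\ref{law}. Hence $X_t$ has density $G_t$, and $X$ solves \eqref{MV}.

Conversely, if $X$ solves \eqref{MV}, then by It\^o's formula $2\pi R\mu_t$ solves
the planar vorticity equation. Gallay and Wayne \cite{GW} proved that $2\pi RG_t$ is
the only solution that is continuous in $L^1\cap L^\infty$ for $t>0$, is bounded in
$L^1$, and tends weakly to $2\pi R\delta_0$ as $t\to0$. So $\mu_t=G_t$, and $X$
solves \eqref{SDEb}.
\end{proof}

\section{A vortex of finite energy}\label{sect-three}

We now construct a Leray solution to which Theorem \ref{general} applies. Data that
vary slowly in one direction were used by Chemin and Gallagher \cite{CG}. Vortex
filaments of large circulation, which have infinite energy, were treated by
Bedrossian, Germain and Harrop-Griffiths \cite{BGH}. The separation of low and high
vertical frequencies in Lemma \ref{linear} is in the spirit of their analysis.

Let $\sigma$ and $d$ be as in Theorem \ref{main-theorem}. For $E\subset\R$ let
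$|E_r|$ be the Lebesgue measure of the $r$-neighborhood of $E$. We choose a
non-empty compact set $E\subset[0,1]$ with $\dim E=d$, and $\beta\in(0,1/2)$, such that
\begin{equation}\label{def-E}
\int_0^1a^{-1-\sigma/2}\,|E_{a^\beta}|^{1/2}\,da<\infty.
\end{equation}
If $d<1-2\sigma$, take a self-similar Cantor set of dimension $d$, or a point if
$d=0$. Then $|E_r|\le cr^{1-d}$, and any $\beta\in(\sigma/(1-d),1/2)$ will do. If
$\sigma=0$ and $d=1$, take $\beta=1/4$ and the symmetric Cantor set whose $n$th
generation consists of $2^n$ intervals of length $2^{-n}(n+1)^{-3}$. It has
dimension one, and $|E_r|\le c(\log(2/r))^{-3}$ for $r\le1$.

Set $\kappa=1/2-\beta$ and
\[\varphi_a(x_h)=\frac{x_h^\perp}{2a^2}\,e^{-|x_h|^2/2a},\qquad
\chi_a(z)=\big(1-a^{-\beta}\operatorname{dist}(z,E)\big)^+.\]
Note that $O_t=\int_t^\infty\varphi_a\,da$. We regard planar vectors as horizontal
vectors in $\R^3$, and define
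\begin{equation}\label{def-u0}
u_0(x)=R\int_0^1\varphi_a(x_h)\chi_a(z)\,da,\qquad w(t)=S_tu_0.
\end{equation}
The field $u_0$ is divergence free. Let $\|\cdot\|_{p,2}$ denote the $L^p$ norm in
$z$ of the $L^2$ norm in $x_h$.

\begin{lemma}\label{data}
We have $u_0\in H^\sigma$. For $0<t\le1$, $2\le p<\infty$ and $z_0\in E$,
\begin{gather}
\|w(t)\|_\infty\le ct^{-1/2},\qquad\|\prt_zw(t)\|_\infty\le ct^{\kappa-1},\qquad
\|\prt_zw(t)\|_{p,2}\le ct^{\kappa-1/2},\label{w-bounds}\\
|w(t,x)-RO_t(x_h)|\le ct^{\kappa-1/2}\big(1+|z-z_0|/\sqrt t\,\big).\label{w-close}
\end{gather}
\end{lemma}

\begin{proof}
By scaling, $\|\varphi_a\|_2=ca^{-1}$, while $\|\nabla\varphi_a\|_2$ and
$\|\varphi_a\|_\infty$ are multiples of $a^{-3/2}$. Also
$|\chi_a'|\le a^{-\beta}\le a^{-1/2}$. Interpolating between $L^2$ and $H^1$ gives
$\|\varphi_a\chi_a\|_{H^\sigma}\le ca^{-1-\sigma/2}|E_{a^\beta}|^{1/2}$. So
$u_0\in H^\sigma$ by \eqref{def-E}.

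The field $\varphi_a$ is a fixed multiple of the rotated gradient of the planar
heat kernel at time $a$. Hence
\[w(t,x)=R\int_0^1\varphi_{a+t}(x_h)\,\chi_{a,t}(z)\,da,\qquad
\chi_{a,t}=e^{t\prt_z^2/2}\chi_a.\]
Here $0\le\chi_{a,t}\le1$, $\|\chi'_{a,t}\|_p\le ca^{-\beta}$ for $2\le p\le\infty$,
and $1-\chi_{a,t}(z)\le a^{-\beta}(\sqrt t+|z-z_0|)$. The estimates follow from
$\int_1^\infty\|\varphi_a\|_\infty\,da<\infty$ and
\[\int_0^\infty(a+t)^{-3/2}a^{-\beta}\,da=ct^{\kappa-1},\qquad
\int_0^\infty(a+t)^{-1}a^{-\beta}\,da=ct^{\kappa-1/2}.\qedhere\]
\end{proof}

A vector field is axisymmetric if it is equivariant under rotations about the $z$
axis. Let $\mathbf e_r,\mathbf e_\vartheta,\mathbf e_3$ be the cylindrical frame.
An axisymmetric field $v$ is the sum of its \emph{swirl} part
$v^s=(v\cdot\mathbf e_\vartheta)\mathbf e_\vartheta$ and its \emph{meridional} part
$v^m=v-v^s$. These are the odd and even parts of $v$ under reflection in a plane
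containing the axis. The form $Q$ commutes with rotations and reflections, and $w$
is a swirl. Consequently $Q(w,v^s)$ is meridional and $Q(w,v^m)$ is a swirl.

For a matrix field $J$ let $\Pi J=\sum_{i,j\le2}\prt_i\prt_j\Delta_h^{-1}J_{ij}$,
where $\Delta_h$ is the horizontal Laplacian. This operator acts in each horizontal
plane, commutes with $\prt_z$, and is bounded for the norms $\|\cdot\|_p$ and
$\|\cdot\|_{p,2}$, $1<p<\infty$.

\begin{lemma}\label{null}
If $v\in L^\infty$ and $v'\in L^p$, $1<p<\infty$, are swirls, then
\[\calP\dv(v\otimes v')=-\prt_z\,\calP\big(\mathbf e_3\,\Pi(v\otimes v')\big).\]
\end{lemma}

\begin{proof}
We have $v\otimes v'=J=f(r,z)\,\mathbf e_\vartheta\otimes\mathbf e_\vartheta$ with
$f\in L^p(\R^3)$. By density we may assume that $f$ is smooth with compact support
away from the axis. Then $\dv J=-(f/r)\mathbf e_r=\nabla_h\phi$, where
$\phi(r,z)=\int_r^\infty f(r',z)\,dr'/r'$. Taking the horizontal divergence shows
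that $\phi=\Pi J$. Finally $\nabla_h\phi=\nabla\phi-\mathbf e_3\prt_z\phi$ and
$\calP\nabla\phi=0$.
\end{proof}

Let $q=6/\kappa$. For $T\le1$ let $\calX$ be the Banach space of axisymmetric
fields $v\in C((0,T];L^2\cap L^q)$ with finite norm
\begin{equation}\label{def-X}
\|v\|=\sup_{0<t\le T}t^{-\kappa}\|v(t)\|_2+\sup_{0<t\le T}t^{1/2-\kappa}\|v(t)\|_q.
\end{equation}
Set $Lv=2Q(w,v)$. For $1<p<\infty$ we have
$\|S_t\calP\dv J\|_p\le ct^{-1/2}\|J\|_p$, and
\begin{equation}\label{beta-int}
\int_0^t(t-s)^{-1/2}s^{-1/2}s^\gamma\,ds=c_\gamma t^\gamma,\qquad\gamma>-1/2.
\end{equation}
So $L$ is bounded on $\calX$, uniformly in $T$. This bound does not become small
as $T\to0$, and the next lemma takes the place of smallness.

\begin{lemma}\label{linear}
For small $T$ the operator $1-L$ is invertible on $\calX$, and the norm of its
inverse is bounded independently of $T$.
\end{lemma}

\begin{proof}
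By the method of continuity it suffices to show that $v=f+\lambda Lv$, with
$v,f\in\calX$ and $0\le\lambda\le1$, implies $\|v\|\le c\|f\|$. No constant below
depends on $T$ or $\lambda$.

\emph{Step 1.} For $A\ge1$ let $M_t=e^{At\prt_z^2/2}$ and $\wt v(t)=M_tv(t)$. Since
$M_s$ is convolution in $z$ with a normal density of variance $As$,
\eqref{w-bounds} gives
\[\|M_s(w\otimes v)(s)-(w\otimes\wt v)(s)\|_p
\le\sqrt{As}\,\|\prt_zw(s)\|_\infty\|v(s)\|_p\le c\sqrt A\,s^{\kappa-1/2}\|v(s)\|_p.\]
Apply $M_t=M_{t-s}M_s$ to the equation for $v$. We obtain
\[\wt v(t)=\wt f(t)-\lambda\int_0^tM_{t-s}S_{t-s}\calP\dv(w\otimes\wt v+\wt v\otimes w)(s)\,ds,\]
where $\|\wt f\|\le\|f\|+c\sqrt A\,T^\kappa\|v\|$.

The swirl part of the integral involves only $\wt v^m$, and the meridional part
only $\wt v^s$. For the meridional part we use Lemma \ref{null} and let the
derivative fall on $M_{t-s}$. The norm of $\prt_zM_{t-s}$ on $L^p$ is at most
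$(A(t-s))^{-1/2}$. By \eqref{beta-int},
\[\|\wt v^s\|\le\|\wt f\|+c_1\|\wt v^m\|,\qquad
\|\wt v^m\|\le\|\wt f\|+c_1A^{-1/2}\|\wt v^s\|,\]
with $c_1$ independent of $A$. Fix $A$ so that $c_1^2A^{-1/2}\le1/2$. Then
\begin{equation}\label{low}
\|\wt v\|\le c\|f\|+cT^\kappa\|v\|.
\end{equation}

\emph{Step 2.} Let $\zeta\in C_c^\infty(\R)$ be even with $\zeta(0)=1$. For $N\ge1$
let $Z_t$ be the Fourier multiplier in $z$ with symbol $\zeta(\sqrt t\,k/N)$. It is
convolution with a Schwartz kernel of integral one and width $\sqrt t/N$, so
\[\|(1-Z_t)h\|_p\le c\min\big(\|h\|_p,\ N^{-1}\sqrt t\,\|\prt_zh\|_p\big).\]
Taking the geometric mean of the two bounds,
\[\|(1-Z_t)S_{t-s}\calP\dv J\|_p\le cN^{-1/2}t^{1/4}(t-s)^{-3/4}\|J\|_p.\]
Hence $\|(1-Z)Lv\|\le cN^{-1/2}\|v\|$. Fix $N$ so that this is at most $\|v\|/2$.

The symbol of $Z_tM_t^{-1}$ is a fixed $C_c^\infty$ function of $\sqrt t\,k$.
Therefore $\|Zv\|\le c\|\wt v\|$. From $v=Zv+(1-Z)f+\lambda(1-Z)Lv$ and \eqref{low}
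we conclude that $\|v\|\le c\|f\|+cT^\kappa\|v\|$. The last term is absorbed when
$T$ is small.
\end{proof}

\begin{proposition}\label{solution}
There exist $T>0$ and a Leray solution $u$ with initial value \eqref{def-u0} such that
\begin{equation}\label{u-close}
\|u(t)-w(t)\|_\infty\le ct^{\kappa/2-1/2},\qquad0<t\le T.
\end{equation}
For each $t_0\in(0,T)$ it is smooth with bounded derivatives on $[t_0,T]\times\R^3$.
\end{proposition}

\begin{proof}
The field $u=w+v$ satisfies $u=w+Q(u,u)$ if
\begin{equation}\label{fixed}
v=Q(w,w)+Lv+Q(v,v).
\end{equation}
For $2\le p<\infty$ we have $\|S_th\|_p\le ct^{1/p-1/2}\|h\|_{p,2}$, and by
\eqref{w-bounds}, $\|\prt_z(w\otimes w)(s)\|_{p,2}\le cs^{\kappa-1}$. Lemma
\ref{null} then gives
\begin{equation}\label{source}
\|Q(w,w)(t)\|_p\le c\int_0^t(t-s)^{1/p-1/2}s^{\kappa-1}\,ds=ct^{\kappa+1/p-1/2}.
\end{equation}
Thus $\|Q(w,w)\|\le c$. For $p\in\{2,q\}$,
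\[\|Q(v,v')(t)\|_p\le c\int_0^t(t-s)^{-1/2-3/(2q)}\|v(s)\|_q\|v'(s)\|_p\,ds.\]
Since $3/(2q)=\kappa/4$, this gives $\|Q(v,v')\|\le cT^{3\kappa/4}\|v\|\,\|v'\|$. By
Lemma \ref{linear}, for small $T$ the map $v\mapsto(1-L)^{-1}(Q(w,w)+Q(v,v))$ is a
contraction on a ball of $\calX$. Its fixed point solves \eqref{fixed}.

To prove \eqref{u-close} we estimate the three terms of \eqref{fixed} once more,
now using also $\|S_th\|_\infty\le ct^{-3/(2p)}\|h\|_p$ with $p=q$ or $p=q/2$. This
bounds $\|v(t)\|_\infty$ by
\[c\int_0^t\Big[(t-s)^{-\frac12-\frac1{2q}}s^{\kappa-1}
+(t-s)^{-\frac12-\frac3{2q}}s^{\kappa-1}
+(t-s)^{-\frac12-\frac3q}s^{2\kappa-1}\Big]ds\le ct^{\kappa/2-1/2}.\]

On each interval $[t_0,T]$ the field $u$ is a bounded mild solution of \eqref{NS}.
Such solutions are smooth, with bounded derivatives away from the initial time
\cite[Section 4]{KNSS}. So \eqref{LEI} holds with equality. Moreover
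$u\otimes u\in L^2([t_0,T]\times\R^3)$, so the energy equality holds on $[t_0,T]$.
It extends to $t_0=0$, because $\|v(t)\|_2\le ct^\kappa$ and hence $u(t)\to u_0$ in
$L^2$. Finally, continue $u$ by a Leray solution started from $u(T/2)$. By
weak--strong uniqueness the two agree on $[T/2,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
Take $u$ from Proposition \ref{solution} and let $F=\{(0,0)\}\times E$. For $x\in F$
put $b(t,y)=u(t,x+y)$. By \eqref{w-bounds}, \eqref{w-close} and \eqref{u-close},
this drift satisfies \eqref{b-bound} and \eqref{close} with $\gamma=\kappa/2$. It has
the required regularity for $t>0$. Now apply Theorem \ref{general}.
\end{proof}

\section{The size of the exceptional set}\label{sect-size}

In this section $u$ is an arbitrary Leray solution. We show that if little energy
is concentrated near $x$, then the stretching is summable over the scales. For
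$y\in\R^3$ and $r>0$ define
\begin{equation}\label{def-alpha}
\alpha(y,r)=\int\frac{r\,|u_0(x)|^2}{r^2+|x-y|^2}\,dx.
\end{equation}
Regularity under a smallness condition of this kind is known; see \cite{CKN,KMT}.
We prove the quantitative form we need. Step 1 below is the weighted energy
estimate of Fern\'andez-Dalgo and Lemari\'e-Rieusset \cite{FL}, and Step 3 localizes
the classical $L^1_tL^\infty_x$ bound \cite{FGT,LR}.

\begin{lemma}\label{local}
There are absolute constants $\eps_0,c>0$ such that if $\alpha=\alpha(y,r)\le\eps_0$,
then $u(r^2,\cdot)$ is $C^2$ near $y$ and
\begin{gather}
r^2|\nabla u(r^2,y)|\le c\alpha^{1/7},\label{loc-grad}\\
\int_0^{r^2}\|u(t)\|_{L^\infty(B(y,r))}\,dt\le cr\alpha^{1/2}.\label{loc-sup}
\end{gather}
\end{lemma}

\begin{proof}
Replacing $u$ by $ru(r^2t,y+rx)$, we may assume $y=0$ and $r=1$.

\emph{Step 1.} Let $\omega(x)=(1+|x|^2)^{-1}$, and put
\[f=\omega^{1/2}|u|,\qquad A(t)=\|f(t)\|_2^2,\qquad D(t)=\int|\nabla u(t)|^2\omega.\]
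We have $|\nabla\omega|\le2\omega^{3/2}$ and $|\Delta\omega|\le c\omega$. We may test
\eqref{LEI} against $\omega$ from time $0$, since $|u|^3+|\pr||u|$ is integrable on
$(0,1)\times\R^3$ and $u(t)\to u_0$ in $L^2$. This gives
\[A(t)+\int_0^tD\le\alpha+c\int_0^tA+c\int_0^t\|(|u|^2+|\pr|)\omega\|_{6/5}\|f\|_6.\]
The weight $\omega^{6/5}$ is in the Muckenhoupt class $A_{6/5}$, so
$\|\pr\omega\|_{6/5}\le c\|f^2\|_{6/5}$. By H\"older's inequality
$\|f^2\|_{6/5}\le\|f\|_2^{3/2}\|f\|_6^{1/2}$, and by Sobolev's inequality
$\|f\|_6^2\le c(A+D)$. The last integrand is thus at most $cA^{3/4}(A+D)^{3/4}$.
Young's inequality yields
\[A(t)+\frac12\int_0^tD\le\alpha+c\int_0^t(A+A^3).\]
The function $A$ is bounded. If $\eps_0$ is small, comparison with the corresponding
differential equation gives
\begin{equation}\label{weighted}
\sup_{t\le1}A(t)+\int_0^1D\le c\alpha.
\end{equation}

\emph{Step 2.} By \eqref{weighted}, $\int_0^1\int_{B(0,2)}|u|^3\le c\alpha^{3/2}$. The
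part of $\pr$ generated by $u\otimes u$ on $B(0,2)$ is controlled in $L^{3/2}$ by the
Calder\'on--Zygmund inequality. The rest is at most $cA(t)$ on $B(0,1)$. So
$\int_0^1\int_{B(0,1)}|\pr|^{3/2}\le c\alpha^{3/2}$, and Proposition \ref{known}(iii)
applies if $\eps_0$ is small. The interpolation inequality
$\|\nabla h\|_\infty\le c\|h\|_2^{2/7}\|h\|_{C^2}^{5/7}$ on $B(0,1/4)$, together with
\eqref{weighted}, proves \eqref{loc-grad}.

\emph{Step 3.} We use $u(t)=S_tu_0+Q(u,u)(t)$ on $B(0,1)$ for $t\le1$. By the
Cauchy--Schwarz inequality $|S_tu_0|\le ct^{-3/4}\alpha^{1/2}$ there. Let $\zeta$ be a
smooth cutoff equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. The kernel of
$S_t\calP\dv$ is bounded by $c|x|^{-4}$, so $(1-\zeta^2)u\otimes u$ contributes at
most $c\alpha$.

It remains to treat $h=\dv(\zeta u\otimes\zeta u)$. By the H\"older and Sobolev
inequalities in Lorentz spaces,
\[\|h\|_{L^{3/2,1}}\le c\|\zeta u\|_{L^{6,2}}\|\nabla(\zeta u)\|_2\le c(A+D).\]
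For any field $h$ we also have
\begin{equation}\label{lorentz}
\int_0^\infty\|S_t\calP h\|_\infty\,dt\le c\|h\|_{L^{3/2,1}}.
\end{equation}
To see this, suppose first that $|h|\le1$ and that $h$ vanishes outside a set of
measure $m$. Then $\|S_t\calP h\|_\infty\le c(mt^{-3/2})^{1/p}$ for $p=2$ and $p=6/5$,
and the smaller of these bounds has integral $cm^{2/3}$. The general case follows by
summing over the sets $\{2^j<|h|\le2^{j+1}\}$. By \eqref{weighted}, \eqref{lorentz}
and Fubini's theorem, $h$ contributes at most $c\alpha$ to the integral in
\eqref{loc-sup}.
\end{proof}

\begin{proposition}\label{good}
Suppose that for some $\eta\in(0,1)$ and $c>0$,
\begin{equation}\label{morrey}
\int_{B(x,r)}|u_0|^2\le cr^{1+\eta},\qquad0<r\le1.
\end{equation}
Then $x\notin\calN(u)$.
\end{proposition}

\begin{proof}
Summing over dyadic annuli gives $\alpha(x,r)\le cr^\eta$ for $r\le1$. Also
$\alpha(y,r)\le2(1+|x-y|^2/r^2)\,\alpha(x,r)$. Put $r(t)=\sqrt t\log(1/t)$. For small
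$t$ and $y\in B(x,r(t))$ we then have $\alpha(y,\sqrt t)\le t^{\eta/4}$. By
\eqref{loc-grad}, $u(t,\cdot)$ is Lipschitz on $B(x,r(t))$ with constant
$ct^{\eta/28-1}$, which is integrable at $0$.

Almost surely $\sup_{s\le t}|W_s|<r(t)/2$ for all small $t$. By \eqref{loc-sup} with
$r=r(t)$, we also have $\int_0^t\|u(s)\|_{L^\infty(B(x,r(t)))}\,ds<r(t)/2$ for small
$t$. So for such $t$ no solution to \eqref{SDE} can leave $B(x,r(t))$ by time $t$. By
Gronwall's inequality, two solutions $X,X'$ with the same $W$ agree up to a positive
random time.

Choose $s_n\downarrow0$ such that $u(s_n)\in H^1$ and $u(s_n+\cdot)$ is a Leray
solution. Condition on the paths of $(X,X',W)$ up to time $s_n$ and apply
Proposition \ref{known}(ii). It shows that, almost surely on the event
$\{X=X'\text{ on }[0,s_n]\}$, the two solutions agree at all times. The probability
of this event tends to one.
\end{proof}

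\begin{proof}[Proof of Theorem \ref{size-theorem}]
Fix $\eta\in(0,1)$ and let $d=1-2\sigma+\eta$. Let $f=|u_0|^2$ if $\sigma=0$, and
\[f(y)=\int\frac{|u_0(y)-u_0(y')|^2}{|y-y'|^{3+2\sigma}}\,dy'\]
if $\sigma>0$. In both cases $f\in L^1$. By \cite[Section 2.4.3]{EG}, for all $x$
outside a set of $d$-dimensional Hausdorff measure zero there is $c=c(x)$ with
$\int_{B(x,r)}f\le cr^d$ for $r\le1$. We claim that \eqref{morrey} holds at such $x$.

This is immediate if $\sigma=0$. Otherwise let $\ol u_r$ be the average of $u_0$ over
$B(x,r)$. Jensen's inequality gives
\[\int_{B(x,r)}|u_0-\ol u_r|^2\le cr^{2\sigma}\int_{B(x,r)}f\le cr^{1+\eta}.\]
Hence $|\ol u_r-\ol u_{r/2}|\le cr^{\eta/2-1}$. Summing over dyadic radii gives
$|\ol u_r|\le cr^{\eta/2-1}$, and the claim follows.

By Proposition \ref{good}, $\dim\calN(u)\le1-2\sigma+\eta$. Let $\eta\to0$. For
$x\notin\calN(u)$, strong existence follows from Proposition \ref{known}(i) and the
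Yamada--Watanabe theorem.
\end{proof}

\section{Index of notation}\label{sect-notation}

The recurring symbols are defined in the following places.
\medskip

\noindent Fields and functions: $O_t$ \eqref{def-O};\quad $V,\Omega$ \eqref{def-V};\quad
$g$ \eqref{def-g};\quad $w$ \eqref{def-u0};\quad $\alpha$ \eqref{def-alpha}
\medskip

\noindent Operators: $S_t,\calP,Q$ \eqref{def-Q};\quad $\Pi,L$ Section \ref{sect-three}
\medskip

\noindent Parameters: $R_0$ \eqref{def-R0};\quad $\beta,\kappa,q$ Section \ref{sect-three}
\medskip

\noindent Processes: $X,W$ \eqref{SDE};\quad $Y,\wt W$ \eqref{def-Y};\quad
$\xi$ \eqref{def-xi};\quad $\rho,\psi$ Section \ref{sect-sim}
\medskip

\noindent Sets and spaces: $\calN(u)$ \eqref{def-N};\quad $E$ \eqref{def-E};\quad
$\calX$ \eqref{def-X}

\end{document}
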